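# Power-law growth of Sobolev norms for the Zakharov–Kuznetsov equation on a cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** High Sobolev norms of solutions of the two-dimensional Zakharov–Kuznetsov equation are known to grow at most polynomially. We prove that on $\mathbb R\times\mathbb T$ polynomial growth really occurs. For every $s>1$, a dense set of data in $H^s$ gives solutions with $\|u(t)\|_{H^s}\ge |t|^{c_*(s-1)^2/(s+3)}$ for all large $|t|$, where $c_*>0$ is absolute. Baire-generic data satisfy this bound along a sequence of times. Generic data in $H^\infty$ give solutions that are unbounded in every $H^s$, $s>1$.

## 1. Introduction

We consider real solutions of
$$
\partial_tu+\partial_x(\Delta u+u^2)=0,\qquad (x,y)\in\mathbb R\times\mathbb T,\quad \mathbb T=\mathbb R/2\pi\mathbb Z. \tag{ZK}
$$
The equation is globally well posed in $H^s=H^s(\mathbb R\times\mathbb T)$ for $s\ge1$ (Molinet and Pilod [MP]; see [NK, Theorem 1.1] for the form used here). That is, each $u_0\in H^s$ generates a solution $S(t)u_0\in C(\mathbb R;H^s)$ that depends continuously on $u_0$, uniformly on bounded time intervals. This is the only result about (ZK) that our proofs use.

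Mass and energy keep the $H^1$ norm bounded. The question behind the work of Côte and Valet [CV] is whether an *energy cascade* occurs: can a higher norm tend to infinity, and how fast?

### Previous results

For (ZK), the known results are upper bounds.

- On $\mathbb R^2$, [CV] gives $\|u(t)\|_{H^s}\lesssim(1+|t|)^{\beta}$ for integers $s\ge2$ and every $\beta>(s-1)/2$.
- On $\mathbb R\times\mathbb T$, Nowicki-Koth [NK, Theorem 1.3] obtains every $\beta>4(s-1)$ for even $s$.

To our knowledge, no solution with an unbounded Sobolev norm was known on either domain.

For the defocusing cubic Schrödinger equation, arbitrarily large finite growth on $\mathbb T^2$ was proved in [CKSTT] and quantified in [GK]. Unbounded orbits on $\mathbb R\times\mathbb T^2$ were found in [HPTV]. Chen [C1] recently constructed unbounded orbits on $\mathbb T^2$, with the rate $\log\|u(t)\|_{H^s}\asymp\sqrt{\log t/\log\log t}$ for $s>2$. Bourgain [B] conjectured that the growth for this periodic equation is always $O(t^\epsilon)$.

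Power-law or faster growth is known for some nondispersive or critical models [GG, GL, C2]. We know of no earlier power-law lower bound for a subcritical equation of KdV or Schrödinger type.

### Results

Let $H^\infty=\bigcap_kH^k$, with its Fréchet topology. Put
$$
s_m=5-\frac{16}{m+3}\quad(1<m<\infty),\qquad s_\infty=5 .
$$
Then $1<s_m<m$, and $m-s_m=(m-1)^2/(m+3)$ for finite $m$.

**Theorem 1.** *There is an absolute constant $c_*>0$ such that the following holds for every $1<m\le\infty$.*

*(a) There is a dense set of $u_0\in H^m$ such that, for every real $s$ with $s_m<s\le m$,*
$$
\lim_{t\to\pm\infty}|t|^{-c_*(s-s_m)}\,\|S(t)u_0\|_{H^s}=\infty .
$$

*(b) For all $u_0$ in a dense $G_\delta$ subset of $H^m$, the same holds with $\limsup$ in each time direction.*

Taking $m=s$ gives, **for every $s>1$**, a dense set of data in $H^s$ with
$$
\|u(t)\|_{H^s}\ge |t|^{c_*(s-1)^2/(s+3)}\qquad\text{for all large }|t|.
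$$
Taking $m=\infty$ gives data in $H^\infty$ with growth at least $|t|^{c_*(s-5)}$ for all $s>5$ at once.

**Theorem 2.** *For all $u_0$ in a dense $G_\delta$ subset of $H^\infty$,*
$$
\limsup_{t\to\pm\infty}\|S(t)u_0\|_{H^s}=\infty\qquad\text{for every }s>1 .
$$

These theorems have the following consequences.

1. Polynomial upper bounds are of the right form on the cylinder. For even $s$, the best growth exponent valid for all small data lies between $c_*(s-1)/5$ and $4(s-1)$. In particular, the analogue of Bourgain's $t^\epsilon$ conjecture is false for (ZK).
2. The threshold $s>1$ is sharp, since every solution is bounded in $H^1$.
3. For $s>1$, every solution that is bounded in $H^s$ is unstable in $H^s$. This includes zero and the line solitons.
4. By scaling, the theorems hold for every circumference. Solutions independent of the additional variables give cascades on $\mathbb R\times\mathbb T^d$ for all $d\ge1$.

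We do not optimize $c_*$. The construction uses periodicity in $y$, and it does not decide whether cascades exist on $\mathbb R^2$.

### The mechanism

In a frame moving at unit speed, a wave with small frequency $\xi$ in $x$ and frequency $n$ in $y$ has time frequency approximately $\xi(n^2-1)$. Waves with $n=\pm1$ are therefore almost static, and they act as diffraction gratings. A suitable grating converts a wave packet of transverse frequency $n$ into one of frequency $n+1$. We line up such gratings along the cylinder and send a packet through them, from frequency $M$ to frequency $N$.

The gratings have bounded frequency, so they can be small in every Sobolev norm. Conservation of the energy flux controls the whole passage, including the reaction of the packet on the gratings. We choose their lengths so that the approximate solution $U$ satisfies $\int\|\partial_xU\|_\infty\,dt=O(\log N)$. Errors are then amplified by only a power of $N$, which allows a cascade in polynomial time. Finally, we superpose infinitely many cascades placed far apart.

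Chains of resonant interactions were used in [CKSTT], and multiphase geometric optics was used for cascades in [CF]. Low modes drive high modes in [MM]. Three-wave envelope systems and their conservation laws are classical [KRB]. The Baire argument follows Hani [H] and Gérard–Grellier [GG].

**Notation.** The letter $C$ and implicit constants are absolute unless a subscript shows a dependence. We write $\Pi_N$ for the orthogonal projection onto the $y$-frequencies $\pm N$. Thus $\|u\|_{H^s}\ge N^s\|\Pi_Nu\|_2$.

## 2. Reduction to finite cascades

The main step is the following proposition, proved in Sections 3–5.

**Proposition 3.** *There are absolute constants $M_0\in\mathbb N$, $M_0\ge3$, and $C_0\ge1$ such that the following holds for $0<\delta\le1$.*

*(I) Let $M,N$ be integers with $M_0\le M<N$ and $M\ge M_0\log N$. For every $t_0\ge(N/\delta)^{C_0}$ there is $g\in C_c^\infty(\mathbb R\times\mathbb T)$ with*
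$$
\|g\|_{H^k}\lesssim_k\delta\,(N^4+M^{k+3})\quad(k\ge0),\qquad 
\|\Pi_NS(t)g\|_2\ge\frac{\delta M^4}{N}\quad(t_0\le t\le2t_0).
$$

*(II) Let $N>M_0$ be an integer. For every sufficiently large $t_0$ there is $g\in C_c^\infty(\mathbb R\times\mathbb T)$ with*
$$
\|g\|_{H^k}\lesssim_k\delta N^4(\log N)^{1/2}\quad(k\ge0),\qquad 
\|\Pi_NS(t)g\|_2\ge\delta N^3\quad(t_0\le t\le2t_0).
$$

We first deduce the theorems from it.

**Lemma 4.** *Let $\mathcal A$ be a real symmetric differential operator with constant coefficients, and let $\lambda\in\mathbb R$. Suppose that real functions $v,V\in C^1([0,t_1];H^\infty)$ satisfy*
$$
v_t+\partial_x(\mathcal Av+\lambda v^2)=0,\qquad V_t+\partial_x(\mathcal AV+\lambda V^2)=\mathcal R .
$$
*Then*
$$
\sup_{[0,t_1]}\|v-V\|_2\le\exp\Big(|\lambda|\int_0^{t_1}\|V_x\|_\infty dt\Big)\Big(\|v(0)-V(0)\|_2+\int_0^{t_1}\|\mathcal R\|_2\,dt\Big).
$$

*Proof.* For $w=v-V$, integration by parts gives $\frac12\frac d{dt}\|w\|_2^2=-\lambda\int V_xw^2-\int\mathcal Rw$. Apply Gronwall's inequality. ∎

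Write $g^{d}(x,y)=g(x-d,y)$.

**Lemma 5.** *Let $\psi,g_1,g_2,\dots\in H^\infty$ with $\sum_j\|g_j\|_{H^1}<\infty$. Suppose that $\|\Pi_{N_j}S(t)g_j\|_2\ge\lambda_j>0$ for $t$ in a compact set $Z_j$. Then there are shifts $d_j$ such that $u_0=\psi+\sum_jg_j^{d_j}$ satisfies*
$$
\|\Pi_{N_j}S(t)u_0\|_2\ge\lambda_j/2\qquad\text{for all } j\text{ and all }t\in Z_j .
$$

*Proof.* We claim that for $\phi,g\in H^\infty$ and every $N$,
$$
\|\Pi_NS(t)(\phi+g^d)\|_2^2\longrightarrow\|\Pi_NS(t)\phi\|_2^2+\|\Pi_NS(t)g\|_2^2\qquad(d\to\infty), \tag{1}
$$
uniformly on bounded time intervals.

Put $F=S(t)\phi$ and $G=S(t)g$. The function $F+G^d$ solves (ZK) with residual $2\partial_x(FG^d)$. On a compact time interval, its gradient is bounded independently of $d$, and $F,G$ range over compact subsets of $H^2$. Since $H^2$ is an algebra in which $C_c^\infty$ is dense, the residual tends to zero in $L^2$, uniformly in $t$. The same compactness gives $\langle\Pi_NF,\Pi_NG^d\rangle\to0$ uniformly. Lemma 4, applied in both time directions, proves (1).

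Let $\psi_j=\psi+\sum_{i\le j}g_i^{d_i}$. By (1), we can choose $d_j$ inductively so large that
$$
\min_{t\in Z_i}\|\Pi_{N_i}S(t)\psi_j\|_2>\lambda_i/2\qquad\text{for all }i\le j .
$$
Now let $j\to\infty$ and use continuity of the flow in $H^1$. ∎

**Proof of Theorem 1.** For large integers $j$, take
$$
t_0=2^j,\qquad N=N_j=\lfloor2^{j/(6C_0)}\rfloor,\qquad\delta=j^{-2}N^{-4}.
$$
Take $M=\lceil N^{4/(m+3)}\rceil$ if $m<\infty$, and $M=\lceil M_0\log N\rceil$ if $m=\infty$. For large $j$ we have $N/\delta\le N^6$, and all hypotheses of Proposition 3(I) hold. We obtain $g_j$ with $\|g_j\|_{H^k}\lesssim_{k}j^{-2}$ for every finite $k\le m$, and
$$
\|\Pi_{N_j}S(t)g_j\|_2\ge\lambda_j:=j^{-2}N_j^{-s_m}\qquad(2^j\le t\le2^{j+1}).
$$
Equation (ZK) is invariant under $(t,x)\mapsto(-t,-x)$. Hence $g_j(-x,y)$ satisfies the same bound for $-2^{j+1}\le t\le-2^j$.

Fix $\psi\in H^\infty$. Apply Lemma 5 to the functions $g_j$, $j\ge j_0$, together with their reflections. The resulting datum $u_0$ lies in $H^m$, and it tends to $\psi$ in $H^m$ as $j_0\to\infty$. Such data are therefore dense. For $2^j\le|t|\le2^{j+1}$ and $j\ge j_0$,
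$$
\|S(t)u_0\|_{H^s}\ge\tfrac12j^{-2}N_j^{\,s-s_m}\gtrsim_s\frac{|t|^{(s-s_m)/(6C_0)}}{(\log|t|)^2}.
$$
This proves (a) with $c_*=1/(7C_0)$.

For (b), consider for large integers $i$ the sets
$$
O_i^\pm=\big\{u_0\in H^m:\ \|\Pi_{N_j}S(\pm2^j)u_0\|_2>\lambda_j/4\ \text{ for some }j\ge i\big\}.
$$
They are open by continuity of the flow, and dense by the construction above. By Baire's theorem their intersection is a dense $G_\delta$. Each of its elements has the required growth. ∎

**Proof of Theorem 2.** Apply Proposition 3(II) with $N_j=2^j$, $\delta=j^{-3}N_j^{-4}$, and a sufficiently large time $t_j\ge j$. Then $\|g_j\|_{H^k}\lesssim_kj^{-5/2}$ for all $k$, and
$$
\|\Pi_{N_j}S(t_j)g_j\|_2\ge\lambda_j:=j^{-3}N_j^{-1}.
$$
For every $s>1$ we have $N_j^s\lambda_j\to\infty$. Lemma 5 and the preceding Baire argument, with $t_j$ in place of the time $2^j$, finish the proof. ∎

## 3. A ladder of resonances

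For $n\ge2$ define
$$
c_n=n^2-1,\qquad \xi_n=\frac1{c_n},\qquad \ell_n=\xi_n-\xi_{n+1},\qquad\beta_n=\frac{c_nc_{n+1}}2,\qquad\kappa_n=\frac{\ell_n}{\beta_n^2}.
$$
Then
$$
\xi_n\asymp n^{-2},\qquad\ell_n\asymp n^{-3},\qquad\beta_n\asymp n^4,\qquad\kappa_n\asymp n^{-11}.
$$

For $p=(\xi_p,\eta_p,\omega_p)\in\mathbb R\times\mathbb Z\times\mathbb R$, put
$$
D(p)=\xi_p(\eta_p^2-1)-\omega_p .
$$
Fix integers $3\le M<N$, and set
$$
k_n=(\xi_n,n,1)\quad(M\le n\le N),\qquad h_n=k_n-k_{n+1}=(\ell_n,-1,0)\quad(M\le n<N).
$$
Let $\mathcal P$ consist of all $\pm k_n$ and $\pm h_n$. The function $D$ vanishes on $\mathcal P$.

**Lemma 6.** *For $p,q\in\mathcal P$, exactly one of the following holds.*

1. *$p+q=0$.*
2. *$p+q\in\mathcal P$, and this relation is a rearrangement of $k_n=k_{n+1}+h_n$ for some $M\le n<N$.*
3. *$|D(p+q)|\gtrsim N^{-4}$.*

*Proof.* Up to order and overall sign, there are six cases:
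$$
\begin{aligned}
D(k_n+k_j)&=(\xi_n+\xi_j)c_{n+j}-2, & D(k_n-k_j)&=(\xi_n-\xi_j)\big((n-j)^2-1\big),\\
D(k_n+h_j)&=c_{n-1}(\ell_j-\ell_{n-1}), & D(k_n-h_j)&=c_{n+1}(\ell_n-\ell_j),\\
D(h_n+h_j)&=3(\ell_n+\ell_j), & D(h_n-h_j)&=\ell_j-\ell_n .
\end{aligned}
$$
The first expression is at least $2$, because $c_{2n}\ge4c_n$.

The second derivative of $z\mapsto(z^2-1)^{-1}$ is at least $6z^{-4}$ for $z>1$. Hence $\ell_n-\ell_{n+1}\gtrsim n^{-4}$. For distinct $n,j\in[2,N]$ we thus have $|\ell_n-\ell_j|\gtrsim N^{-4}$ and $|\xi_n-\xi_j|\gtrsim N^{-3}$.

So every expression in the table has modulus $\gtrsim N^{-4}$, unless $p+q=0$ or the sum is one of
$$
\pm(k_n-k_{n+1})=\pm h_n,\qquad k_n+h_{n-1}=k_{n-1},\qquad k_n-h_n=k_{n+1}.
$$
This proves the lemma. ∎

Give the waves amplitudes $W_{k_n}=A_n$, $W_{h_n}=iB_n$ and $W_{-p}=\overline{W_p}$, where $A_n,B_n$ are real functions of slow variables $(\tau,X)$. The envelope equations needed in Section 5 are
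$$
\big(\partial_\tau+(\eta_r^2-1)\partial_X\big)W_r=i\xi_r\sum_{\substack{(p,q)\in\mathcal P^2\\ p+q=r}}W_pW_q\qquad(r\in\mathcal P). \tag{2}
$$
By Lemma 6, they read
$$
(\partial_\tau+c_n\partial_X)A_n=2\xi_n(B_{n-1}A_{n-1}-B_nA_{n+1}),\qquad\partial_\tau B_n=2\ell_nA_nA_{n+1}. \tag{3}
$$
Terms with an index out of range are omitted.

Set $A_n=\xi_na_n$ and $B_n=\beta_nb_n$. Since $2\beta_n\xi_n\xi_{n+1}=1$, system (3) becomes
$$
\Xi\,\partial_\tau a+\partial_Xa=J(b)a,\qquad\partial_\tau b_n=\kappa_na_na_{n+1}. \tag{4}
$$
Here $a=(a_M,\dots,a_N)$, $\Xi=\operatorname{diag}(\xi_n)$, and $J(b)$ is the antisymmetric matrix given by
$$
(J(b)a)_n=b_{n-1}a_{n-1}-b_na_{n+1}.
$$

## 4. A cascade for the envelope system

### 4.1. The data

Let $P\in\{M,N\}$. The choice $P=M$ will give part (I) of Proposition 3, and $P=N$ will give part (II). Define the grating lengths
$$
R_n=n\min(1,n/P)^8\qquad(M\le n<N).
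$$
Put $X_M=0$, $X_{n+1}=X_n+R_n$ and $I_n=[X_n,X_{n+1}]$.

Fix once and for all real functions $f,\chi\in C_c^\infty((0,1))$ with $\int f^2=1$ and $\int\chi=\pi/2$. We solve (4) with
$$
a_M(0,X)=P^4f(-\xi_MX),\qquad a_n(0,X)=0\quad(n>M),
$$
$$
b_n(0,X)=b_n^0(X):=\frac1{R_n}\,\chi\Big(\frac{X-X_n}{R_n}\Big).
$$
The packet starts in $X<0$, and the $n$th grating lies in $I_n$. In the variables of (3),
$$
\|A_M(0)\|_2\asymp\frac{P^4}M,\qquad \sum_n\|B_n(0)\|_2^2\asymp\sum_n\frac{n^8}{R_n}\lesssim
\begin{cases}N^8,&P=M,\\ N^8\log N,&P=N.\end{cases} \tag{5}
$$
Define
$$
\tau_*=\sum_{M\le n<N}\xi_nR_n,\qquad T=2(\tau_*+1).
$$
Since $R_n\le n$,
$$
2\le T\lesssim1+\log(N/M)\le\min(\log N,\ N/M). \tag{6}
$$

### 4.2. The flux estimate

Let $z$ be a compactly supported Lipschitz function from $[0,T]\times\mathbb R$ to $\mathbb R^{N-M+1}$. With $|\cdot|$ the Euclidean norm, put
$$
E(z;\tau)=\int\langle\Xi z,z\rangle\,dX,\qquad
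\|z\|_*^2=\max\Big\{\sup_{\tau}E(z;\tau),\ \sup_X\int_0^T|z|^2d\tau\Big\}.
$$
Suppose that $\Xi z_\tau+z_X=J(b)z+F$. By antisymmetry,
$$
\partial_\tau\langle\Xi z,z\rangle+\partial_X|z|^2=2\langle F,z\rangle .
$$
Integration over the sets $[0,\tau]\times(-\infty,X]$ gives
$$
\|z\|_*^2\le E(z;0)+2\iint|\langle F,z\rangle|\,d\tau\,dX. \tag{7}
$$
The same estimate holds on shorter time intervals.

System (4) is semilinear hyperbolic with constant speeds. It has a unique smooth solution, compactly supported in $X$, which continues as long as it stays bounded. Estimate (7) with $z=a$, followed by integration of the equation for $b_n$, gives
$$
\|a\|_*\le P^4,\qquad|b_n(\tau,X)-b_n^0(X)|\le\kappa_nP^8. \tag{8}
$$
Thus $b$ stays bounded. Then $a$ solves a linear transport system with bounded coefficients, so it also stays bounded. The solution therefore exists on all of $[0,T]$.

We also have
$$
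b(\tau,X)=0\qquad\text{for }X\le0. \tag{9}
$$
To see this, let
$$
G(\tau)=\int_{-\infty}^0\Big(\sum_{n>M}\xi_na_n^2+\sum_nb_n^2\Big)dX .
$$
The boundary term in $G'$ is nonpositive. Every other term is a multiple of $\int_{-\infty}^0 b_na_na_{n+1}$, and both $b_n$ and $a_{n+1}$ appear in $G$. Since $a$ is bounded, $G'\le C_{a,N}G$. As $G(0)=0$, we get $G=0$.

### 4.3. The packet reaches frequency $N$

**Lemma 7.** *If $M_0$ is large enough and $M\ge M_0$, then*
$$
\|A_N(\tau)\|_2\ge\frac{P^4}{2N}\qquad(T/2\le\tau\le T).
$$

*Proof.* Let $\mathbf e_M,\dots,\mathbf e_N$ be the standard basis. Let $\alpha_n(X)=\int_{X_n}^Xb_n^0$, so that $\alpha_n(X_{n+1})=\pi/2$. Define
$$
\mathbf e(X)=\begin{cases}\mathbf e_M,&X\le0,\\ \cos\alpha_n(X)\,\mathbf e_n+\sin\alpha_n(X)\,\mathbf e_{n+1},&X\in I_n,\\ \mathbf e_N,&X\ge X_N.\end{cases}
$$
This function is smooth and satisfies $\mathbf e'=J(b^0)\mathbf e$.

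Let $\rho$ be the continuous piecewise linear function with $\rho(0)=0$ and slope $\xi_M$ on $X<0$, slope $\xi_n$ on $I_n$, and slope $\xi_N$ on $X>X_N$. Then $\rho(X_N)=\tau_*$. Put
$$
\tilde a(\tau,X)=P^4f(\tau-\rho(X))\,\mathbf e(X),\qquad z=a-\tilde a .
$$
We have $z(0)=0$ and $\Xi z_\tau+z_X=J(b)z+F$, where
$$
F=J(b-b^0)\tilde a-P^4f'(\tau-\rho)\,(\Xi-\rho')\,\mathbf e .
$$
We estimate $F$ in three regions.

- For $X<0$, (9) gives $F=0$.
- On $I_n$, only components $n$ and $n+1$ of $\mathbf e$ are nonzero. Thus $|(\Xi-\rho')\mathbf e|\le\ell_n$, and (8) gives $|J(b-b^0)\mathbf e|\lesssim n^{-11}P^8$.
- For $X>X_N$, we have $(\Xi-\rho')\mathbf e=0$ and $|J(b-b^0)\mathbf e|\lesssim N^{-11}P^8$. Moreover $F=0$ for $X>X_N+c_NT$.

Using $R_n\le n$, $P^8R_n\le n^9$ and (6), we obtain
$$
P^{-4}\int\|F(\cdot,X)\|_{L^2(0,T)}\,dX\lesssim\sum_{n=M}^{N-1}\big(n^{-3}+n^{-11}P^8\big)R_n+N^{-9}P^8T\lesssim\frac1M .
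$$
By (7) and Cauchy–Schwarz in $\tau$,
$$
\|z\|_*\lesssim P^4/M. \tag{10}
$$

For $\tau\ge T/2=\tau_*+1$, the function $\tilde a(\tau)$ is supported in $X>X_N$, and $\int\xi_N\tilde a_N^2\,dX=P^8$. If $M_0$ is large, (10) gives $\xi_N^{1/2}\|a_N(\tau)\|_2\ge P^4/2$. The lemma follows because $A_N=\xi_Na_N$ and $\xi_N^{1/2}\ge1/N$. ∎

### 4.4. Polynomial bounds

Write $W=(A,B)$, with the Euclidean norm on its components. Define
$$
\Gamma=\sup_{[0,T]\times\mathbb R}\Big(\sum_n\xi_n|A_n|+\sum_n\ell_n|B_n|\Big),\qquad K=1+\sup_{0\le\tau\le T}\|W(\tau)\|_{H^4(\mathbb R)}.
$$
Both are finite for either choice of $P$. The next lemma is the source of the power law.

**Lemma 8.** *If $M_0$ is large enough, $P=M$ and $M\ge M_0\log N$, then $\Gamma\lesssim1$ and $K\le N^C$.*

*Proof.* **Step 1: the time derivative.** Let $\mu=\sup|a|$, and write a dot for $\partial_\tau$. Differentiating (4) gives
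$$
\Xi\dot a_\tau+\dot a_X=J(b)\dot a+J(\dot b)a .
$$
The supports of $a(0)$ and $b^0$ are disjoint. Hence $\dot a(0,X)=M^4f'(-\xi_MX)\mathbf e_M$, and $E(\dot a;0)\lesssim M^8$.

We have $|\dot b_n|\le\kappa_n\mu^2$ and $\kappa_n\lesssim M^{-9}(\xi_n\xi_{n+1})^{1/2}$. Therefore
$$
|\langle J(\dot b)a,\dot a\rangle|=\Big|\sum_n\dot b_n(a_n\dot a_{n+1}-a_{n+1}\dot a_n)\Big|\lesssim\mu^2M^{-9}\langle\Xi a,a\rangle^{1/2}\langle\Xi\dot a,\dot a\rangle^{1/2}.
$$
By (7) and (8), $\|\dot a\|_*^2\lesssim M^8+T\mu^2M^{-5}\|\dot a\|_*$. This gives
$$
\|\dot a\|_*\lesssim M^4+T\mu^2M^{-5}.
$$
Integrating $\partial_\tau|a|^2$ at fixed $X$, we find
$$
\mu^2\le\sup|a(0)|^2+2\|a\|_*\|\dot a\|_*\lesssim M^8+\frac TM\,\mu^2 .
$$
By (6), $T/M\lesssim1/M_0$, so the last term can be absorbed when $M_0$ is large. Thus $\mu\lesssim M^4$ and $\|\dot a\|_*\lesssim M^4$.

**Step 2: the bound for $\Gamma$.** Let $z=a-\tilde a$ as before. Step 1 and the formula for $\tilde a$ give $\|\dot z(\cdot,X)\|_{L^2(0,T)}\lesssim M^4$. Since $z(0)=0$, (10) yields
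$$
|z(\tau,X)|^2\le2\|z(\cdot,X)\|_{L^2(0,T)}\|\dot z(\cdot,X)\|_{L^2(0,T)}\lesssim M^7 .
$$
At each point, $\tilde a$ has at most two nonzero components, both $O(M^4)$. Hence
$$
\sum_n\xi_n|A_n|\le\sum_n\xi_n^2|\tilde a_n|+\Big(\sum_{n\ge M}\xi_n^4\Big)^{1/2}|z|\lesssim1+M^{-7/2}M^{7/2}\lesssim1 .
$$
The functions $b_n^0$ have disjoint supports, and $|b_n^0|\lesssim1/n$ because $R_n=n$. By (8),
$$
\sum_n\ell_n|B_n|\lesssim\sum_nn|b_n^0|+M^8\sum_{n\ge M}n^{-10}\lesssim1 .
$$
Thus $\Gamma\lesssim1$.

**Step 3: the bound for $K$.** Let $Y_j(\tau)=\|\partial_X^jW(\tau)\|_2$. Initially $Y_j\le N^C$ for $j\le4$. Since $\xi_n=\xi_{n+1}+\ell_n$, system (3) conserves $Y_0$.

For $1\le j\le4$, differentiate (3) $j$ times and pair the result with $\partial_X^jW$. The transport terms integrate to zero. Using $\xi_n=\xi_{n+1}+\ell_n$ again, the terms in which all $j$ derivatives fall on one factor add up to
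$$
2\sum_n\int\Big(\xi_nA_n\,B_n^{(j)}A_{n+1}^{(j)}-\xi_{n+1}A_{n+1}\,B_n^{(j)}A_n^{(j)}-\ell_nB_n\,A_n^{(j)}A_{n+1}^{(j)}\Big)dX .
$$
This is $O(\Gamma Y_j^2)$. By the inequality $\|\partial_X^iW\|_\infty\lesssim(Y_iY_{i+1})^{1/2}$, the remaining terms are at most
$$
CY_j\sum_{i=1}^{j-1}(Y_iY_{i+1})^{1/2}\,Y_{j-i}.
$$
Young's inequality now gives
$$
\frac d{d\tau}Y_j^2\le CY_j^2+C(1+Y_1+\dots+Y_{j-1})^6 .
$$
Since $T\lesssim\log N$, Gronwall's inequality and induction give $Y_j\le N^C$ on $[0,T]$ for $j\le4$. ∎

## 5. Proof of Proposition 3

Fix $M_0$ so that Lemmas 7 and 8 hold. For part (I), take $P=M$. For part (II), take $M=M_0$ and $P=N$. Let $W$ be the envelope solution of Section 4. It depends on neither $\delta$ nor $t_0$.

### 5.1. Rescaling

Put
$$
\varepsilon=\delta\Big(\frac T{2t_0}\Big)^{1/2},\qquad\nu=\frac\varepsilon{\delta^2}.
$$
We assume for now that
$$
\varepsilon\,\delta^{-4}N^{C_1}K^4e^{(2\Gamma+2)T}\le1,\qquad\varepsilon\le\min_nR_n, \tag{11}
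$$
where $C_1$ is a large absolute constant. We verify (11) in Section 5.4. It implies $\varepsilon\le\nu\le1$.

Write
$$
u(t,x,y)=\varepsilon\,v(t',x',y),\qquad t'=\nu t,\qquad x'=-\nu(x+t).
$$
Then (ZK) is equivalent to
$$
v_{t'}+\partial_{x'}\big(Lv-\nu^2v_{x'x'}-\varepsilon v^2\big)=0,\qquad L=-\partial_y^2-1 . \tag{12}
$$
The norms are related by
$$
\|u(t)\|_2=\delta\varepsilon^{1/2}\|v(t')\|_2, \tag{13}
$$
and the same relation holds after applying $\Pi_N$.

The slow variables are $\tau=\varepsilon t'$ and $X=\varepsilon x'$. By the choice of $\varepsilon$, the interval $t_0\le t\le2t_0$ corresponds to $T/2\le\tau\le T$.

### 5.2. The approximate solution

For $p\in\mathbb R\times\mathbb Z\times\mathbb R$, let $\varphi_p=\xi_px'+\eta_py-\omega_pt'$ and $\mathcal T_p=\partial_\tau+(\eta_p^2-1)\partial_X$. Every smooth function $G(\tau,X)$ satisfies
$$
(\partial_{t'}+\partial_{x'}L)(Ge^{i\varphi_p})=\big(iD(p)G+\varepsilon\mathcal T_pG\big)e^{i\varphi_p}. \tag{14}
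$$
Define the real functions
$$
v_0=\sum_{p\in\mathcal P}W_pe^{i\varphi_p},\qquad
v_1=\sum_{D(p+q)\ne0}\frac{\xi_p+\xi_q}{D(p+q)}W_pW_q\,e^{i\varphi_{p+q}},\qquad V=v_0+\varepsilon v_1 .
$$
Here and below, double sums run over ordered pairs $(p,q)\in\mathcal P^2$.

Insert $V$ into (12). The terms of order one vanish because $D=0$ on $\mathcal P$. At order $\varepsilon$, the nonlinearity contributes
$$
-\varepsilon\sum_{p,q}i(\xi_p+\xi_q)W_pW_q\,e^{i\varphi_{p+q}}.
$$
Consider the three cases of Lemma 6. Pairs with $p+q=0$ have coefficient zero. Pairs with $p+q\in\mathcal P$ cancel against the linear contribution of $v_0$, by (2) and (14). All other pairs cancel against the linear contribution of $\varepsilon v_1$. The residual is therefore exactly
$$
\begin{aligned}
\mathcal R={}&\varepsilon^2\sum_{D(p+q)\ne0}\frac{\xi_p+\xi_q}{D(p+q)}\,\mathcal T_{p+q}(W_pW_q)\,e^{i\varphi_{p+q}}-\varepsilon^2\sum_{p,q}\partial_X(W_pW_q)\,e^{i\varphi_{p+q}}\\
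&-\varepsilon^2\partial_{x'}\big(2v_0v_1+\varepsilon v_1^2\big)-\nu^2\partial_{x'}^3V .
\end{aligned}
$$

Eliminate the $\tau$-derivatives by (2) and expand. This gives at most $N^C$ terms. By Lemma 6 and $\varepsilon\le\nu\le1$, each has a coefficient of size at most $\nu^2N^C$. Each coefficient multiplies a phase and a product of between one and four factors $\partial_X^jW_p$ with $j\le3$.

We estimate one factor in $L^2$, which costs $\varepsilon^{-1/2}$ in the variable $x'$, and the others in $L^\infty$. We treat $v_1$ and $\partial_{x'}V$ in the same way. For $0\le t'\le T/\varepsilon$ this yields
$$
\|\mathcal R\|_2\le N^CK^4\nu^2\varepsilon^{-1/2},\qquad\|v_1\|_2\le N^CK^2\varepsilon^{-1/2},\qquad\|\partial_{x'}V\|_\infty\le2\Gamma+\varepsilon N^CK^2 . \tag{15}
$$
In the last bound, $2\Gamma$ accounts for the terms where the derivative falls on a phase of $v_0$. Every other term carries a factor $\varepsilon$. By (11), $\|\partial_{x'}V\|_\infty\le2\Gamma+1$.

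### 5.3. The exact solution

Let $g(x,y)=\varepsilon v_0(0,-\nu x,y)$, let $u(t)=S(t)g$, and let $v$ be the corresponding solution of (12). Then $v(0)-V(0)=-\varepsilon v_1(0)$.

Apply Lemma 4 on $[0,T/\varepsilon]$, with $\mathcal A=L-\nu^2\partial_{x'}^2$ and $\lambda=-\varepsilon$. By (15) and the identity $\nu^2/\varepsilon=\varepsilon\delta^{-4}$,
$$
\varepsilon^{1/2}\|v-v_0\|_2\le e^{(2\Gamma+1)T}N^CK^4\big(\varepsilon+T\varepsilon\delta^{-4}\big)\le\frac1{2N}.
$$
The last inequality follows from (11) when $C_1$ is large enough.

The only terms of $v_0$ with $y$-frequency $\pm N$ are those with $p=\pm k_N$. Lemma 7 therefore gives
$$
\varepsilon^{1/2}\|\Pi_Nv_0\|_2=\sqrt{4\pi}\,\|A_N(\tau)\|_2\ge\sqrt\pi\,\frac{P^4}N\qquad(T/2\le\tau\le T).
$$
Since $\sqrt\pi-\frac12>1$, we conclude from (13) that
$$
\|\Pi_NS(t)g\|_2\ge\frac{\delta P^4}N\qquad(t_0\le t\le2t_0).
$$
This is the required lower bound in both (I) and (II).

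The initial datum is
$$
g=2\varepsilon A_M(0,X)\cos(\xi_Mx'+My)-2\varepsilon\sum_nB_n(0,X)\sin(\ell_nx'-y),
$$
where $x'=-\nu x$ and $X=-\varepsilon\nu x$. It is smooth and compactly supported, and its terms have disjoint supports.

Since $\nu\le1$ and $\varepsilon\le\min(1,R_n)$, taking $j$ derivatives in $x$ costs a factor $O_j(1)$. A derivative in $y$ costs $M$ on the first term and $1$ on the others. Hence, for integers $k\ge0$,
$$
\|g\|_{H^k}\lesssim_k\delta M^k\|A_M(0)\|_2+\delta\Big(\sum_n\|B_n(0)\|_2^2\Big)^{1/2}.
$$
Interpolating the two parts separately extends this to real $k\ge0$. By (5), this gives the upper bounds in (I) and (II).

### 5.4. Verification of (11)

In case (II), the quantities $K,\Gamma,T,R_n$ do not depend on $t_0$, while $\varepsilon\to0$ as $t_0\to\infty$. So (11) holds for all sufficiently large $t_0$.

In case (I), $R_n=n\ge1$. Lemma 8 and (6) give $K^4e^{(2\Gamma+2)T}\le N^C$. Thus (11) holds whenever $\varepsilon\le\delta^4N^{-C}$. Since $\varepsilon=\delta(T/2t_0)^{1/2}$ and $T\lesssim\log N$, this is true for all $t_0\ge(N/\delta)^{C_0}$, with $C_0$ a sufficiently large absolute constant.

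This proves Proposition 3, and with it Theorems 1 and 2. ∎
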